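\documentclass[10pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\CC{\mathbb C}
\def\TH{\tilde H}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cW{\mathcal W}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\fa{\mathfrak a}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frob}{Frob}

\title[Touch points and Schur positivity]{A proof of Haglund's Schur positivity conjecture for $\Delta_{s_\nu}\nabla E_{n,k}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The polynomial $\nabla E_{n,k}$ enumerates the parking functions of size $n$ with $k$ cars on the main diagonal. We prove Haglund's conjecture that $\Delta_{s_\nu}\nabla E_{n,k}$ is Schur positive for all $n$, $k$ and all partitions $\nu$. The result is obtained in a stronger form, which also gives the Schur positivity of $(-1)^{n-1}\Delta_{s_\nu}\nabla p_n$. Summation over $k$ recovers Haiman's theorem on $\Delta_{s_\nu}\nabla e_n$. The proof extends Haiman's vanishing theorem from the Hilbert scheme of points in the plane to the locus of subschemes that meet a fixed line in length at least $k$.
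\end{abstract}
\maketitle

\section{Introduction}

A parking function of size $n$ is a labelled Dyck path. The path may be recorded by its diagonal numbers $u_1,\dots,u_n$, where $u_1=0$ and $0\le u_i\le u_{i-1}+1$. The indices with $u_i=0$ are its \emph{touch points}, and their spacing is its diagonal composition. Garsia, Xin and Zabrocki \cite{GXZ} enumerated a three shuffle family of parking functions with a prescribed composition. Theirs is a case of the conjecture of Haglund, Morse and Zabrocki \cite{HMZ}, later proved in full by Carlsson and Mellit \cite{CM}.

The oldest refinement of this kind retains only the number of touch points. It rests on the symmetric functions $E_{n,k}$ of Garsia and Haglund \cite{GH}, defined by
\begin{equation}\label{eq:E}
e_n\Big[X\frac{1-z}{1-q}\Big]=\sum_{k=1}^n\frac{(z;q)_k}{(q;q)_k}\,E_{n,k}.
\end{equation}
One has $e_n=\sum_kE_{n,k}$. By \cite{HMZ,CM}, in the notation of \cite{GXZ},
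\[
\nabla E_{n,k}=\sum_{PF\text{ with $k$ touch points}}t^{area(PF)}q^{dinv(PF)}Q_{ides(PF)}[X].
\]

The operator $\nabla$ belongs to a larger family \cite{BGHT}. Let $\TH_\mu$ be the modified Macdonald basis. Let $B_\mu=\sum_{c\in\mu}q^{a'(c)}t^{l'(c)}$, with $a',l'$ the coarm and coleg, and let $[k]_q=1+q+\dots+q^{k-1}$. For a symmetric function $f$ and $k\ge0$ set
\[
\Delta_f\,\TH_\mu=f[B_\mu]\,\TH_\mu,\qquad
\Delta^{(k)}_f\,\TH_\mu=f\big[B_\mu-[k]_q\big]\,\TH_\mu .
\]
In degree $n$ we have $\nabla=\Delta_{e_n}$, and $\Delta_f^{(1)}$ is the operator usually written $\Delta'_f$. \emph{Schur positive} will mean that all Schur coefficients lie in $\mathbb N[q,t]$.

Haiman \cite{H02} proved that $\Delta_{s_\nu}\nabla e_n$ is Schur positive for every $\nu$. Haglund \cite{Hag04} conjectured that this remains true for each number of touch points separately (see also \cite{Zab}). Our main result establishes the conjecture, and somewhat more.

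\begin{theorem}\label{thm:main}
For all $1\le k\le n$ and every partition $\nu$, the symmetric functions
\begin{equation}\label{eq:main}
a)\ \ \Delta^{(k)}_{s_\nu}\nabla E_{n,k},
\qquad\qquad
b)\ \ \frac{[n]_q}{[k]_q}\,\Delta^{(k)}_{s_\nu}\nabla E_{n,k}
\end{equation}
are Frobenius series of finite dimensional bigraded $S_n$-modules, and are Schur positive. In particular $\Delta_{s_\nu}\nabla E_{n,k}$ is Schur positive.
\end{theorem}

The last assertion follows from $a)$ because, for $0\le j\le k$,
\begin{equation}\label{eq:skew}
\Delta^{(j)}_{s_\nu}=\sum_{\lambda\subseteq\nu}s_{\nu/\lambda}[q^j+\dots+q^{k-1}]\;\Delta^{(k)}_{s_\lambda}.
\end{equation}
Differentiating \eqref{eq:E} at $z=1$ gives the identity $(-1)^{n-1}p_n=\sum_k\frac{[n]_q}{[k]_q}E_{n,k}$ of \cite{CL}. Thus $b)$ and \eqref{eq:skew} yield the following.

\begin{cor}\label{cor:p}
For every $\nu$, both $(-1)^{n-1}\Delta_{s_\nu}\nabla p_n$ and $(-1)^{n-1}\Delta'_{s_\nu}\nabla p_n$ are Schur positive.
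\end{cor}

The earlier cases of Haglund's conjecture known to us come from combinatorial formulas, together with the Schur positivity of LLT polynomials \cite{GrH}. These are the cases $\nu=\emptyset$ \cite{CM}, $\nu=(m^n)$ \cite{Mel} and $\nu=(m)$ \cite{DIV}. Likewise, for $\Delta_{s_\nu}$, Corollary \ref{cor:p} was known when $\nu=\emptyset$ \cite{Ser} and $\nu=(m^n)$ (see \cite{QZ}). Our proof uses none of these results, and it does not produce a combinatorial formula. Nor does it address the refinement by individual compositions proposed in \cite{Zab}.

Here is a small instance. We have
\[
\nabla E_{3,2}=t(1+q)\,\frac{\TH_3-\TH_{21}}{q^2-t}=t(1+q)(s_{21}+q\,s_{111}),
\]
which accounts for the six parking functions of size $3$ with two touch points. The alphabet $B_\mu-[2]_q$ equals $q^2$ for $\mu=(3)$ and $t$ for $\mu=(2,1)$. Hence
\[
\Delta^{(2)}_{s_1}\nabla E_{3,2}=t(1+q)\big(s_3+(q+q^2+t)s_{21}+(q^3+qt)s_{111}\big).
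\]
Part $b)$ says here that $1+q$ may be replaced by $1+q+q^2$.

Theorem \ref{thm:main} will be derived from a geometric statement, in which touch points become points of intersection with a line. Let $H_n$ be the Hilbert scheme of ideals $I\subset\CC[x,y]$ of colength $n$. Let $B$ be the tautological bundle, with fibre $\CC[x,y]/I$, and let $P$ be the Procesi bundle. Let $L\subset\CC^2$ be the line $y=0$, and put
\[
\kappa(I)=\dim\CC[x,y]/(I+(y)).
\]
The locus $\kappa\ge k$ is a closed subscheme $D_k\subseteq H_n$, defined by the minors of size $n-k+1$ of multiplication by $y$ on $B$.

Next consider the tuples $(z_1,\dots,z_n;w_1,\dots,w_l)$ of points of $\CC^2$ in which every $w_u$ equals some $z_i$, and $z_i\in L$ for at least $k$ indices $i$. They form a union of linear subspaces. We denote its reduced coordinate ring by $R_k(n,l)$. For $k=0$ this is Haiman's polygraph ring $R(n,l)$.

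\begin{theorem}\label{thm:van}
For all $0\le k\le n$ and $l\ge0$, the scheme $D_k$ is reduced, and
\[
H^0(D_k,P\otimes B^{\otimes l})=R_k(n,l),\qquad
H^i(D_k,P\otimes B^{\otimes l})=0\quad(i>0).
\]
\end{theorem}

The case $k=0$ is Haiman's vanishing theorem \cite{H02}. We use that theorem, and we also follow its strategy of passing from a freeness statement to a vanishing statement through the derived McKay correspondence. The freeness we need is already in \cite{H01}, where the rings $R_k(n,l)$ occur as auxiliary objects in the proof of the polygraph theorem. What is new here is their identification on $D_k$, and the complex that leads from there to $\nabla E_{n,k}$.

Section 2 lists the results we quote and proves two lemmas. Section 3 contains the proof of Theorem \ref{thm:van}. In Section 4 we construct the modules of Theorem \ref{thm:main} and compute their Frobenius series.

\section{Auxiliary identities and results}

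Write $z_i=(x_i,y_i)$ and $w_u=(a_u,b_u)$, and let $R=\CC[x_1,y_1,\dots,x_n,y_n]$. All modules and sheaves are bigraded, with $x$ of weight $q$ and $y$ of weight $t$. We set $M=(1-q)(1-t)$ and
\[
\Pi_\mu=\prod_{c\in\mu,\ c\ne(0,0)}\big(1-q^{a'(c)}t^{l'(c)}\big),\qquad \mathbf\Pi\,\TH_\mu=\Pi_\mu\TH_\mu .
\]
We need one symmetric function identity, due to Haglund \cite{Hag04}; see also \cite{Hag08,DR}.

\begin{prop}\label{prop:hag}
For $1\le k\le n$,
\[
\nabla E_{n,k}=t^{n-k}(1-q^k)\;\mathbf\Pi\Big(h_k\big[\tfrac X{1-q}\big]\,h_{n-k}\big[\tfrac XM\big]\Big).
\]
\end{prop}

The next four propositions are Haiman's. Let $X_n$ be the reduced fibre product of $H_n$ and $(\CC^2)^n$ over $(\CC^2)^n/S_n$, and let $\rho:X_n\to H_n$ be the projection.

\begin{prop}[\cite{H01,H02}]\label{prop:proc}
The variety $X_n$ is Gorenstein of dimension $2n$, and $P=\rho_*\cO_{X_n}$ is locally free of rank $n!$. The sign component of $P$ is $\bigwedge^nB$, with the alternant $\det(f_j(z_i))$ corresponding to $f_1\wedge\dots\wedge f_n$. Multiplication followed by antisymmetrization is a perfect pairing $P\otimes P\to\bigwedge^nB$.
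\end{prop}

\begin{prop}[\cite{H02}, using \cite{BKR}]\label{prop:bkr}
The functor $\Phi=R\Gamma(H_n,P\otimes-)$ is an equivalence from the bounded derived category of coherent sheaves on $H_n$ to that of finitely generated $S_n$-equivariant $R$-modules. Moreover $\Phi(B^{\otimes l})=R(n,l)$. Under this identification, polynomials in the $x_i,y_i$ are sections of $P$, and polynomials in the $a_u,b_u$ are sections of $B^{\otimes l}$.
\end{prop}

The inverse of $\Phi$ is its left adjoint
\[
\Psi(F)=\big(P^\vee\otimes^L_RF\big)^{S_n}.
\]
The isomorphism $\Psi\Phi(\cG)\to\cG$ is the counit, which contracts $P^\vee$ against $P$.

\begin{prop}[{\cite[\S4.5]{H01}}]\label{prop:free}
Each $R_k(n,l)$ is a free $\CC[x_1,\dots,x_n]$-module.
\end{prop}

Indeed, Haiman proves that $R(n,l)$ has a $\CC[y_1,\dots,y_n]$-basis such that the ideal of each of his reduced arrangements $Y(m,r,j)$ is spanned by a subset of the basis. The arrangement $Y(k,n,0)$ is the part of the polygraph on which at least $k$ of the $x_i$ vanish. Proposition \ref{prop:free} is this case, with $x$ and $y$ interchanged.

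For a bigraded coherent sheaf $\cG$ on $H_n$, put
\[
\mathcal F(\cG)=\sum_i(-1)^i\Frob H^i(H_n,P\otimes\cG).
\]
Let $I_\mu$ be the monomial ideal whose quotient has character $B_\mu$, so that $\kappa(I_\mu)=\mu_1$. Let $[\cG]_\mu$ be the alternating character of the derived fibre of $\cG$ at $I_\mu$.

\begin{prop}[{\cite[\S3]{H02}}]\label{prop:ab}
With $a(c),l(c)$ denoting arm and leg,
\[
\mathcal F(\cG)=\sum_{\mu\vdash n}\frac{[\cG]_\mu\,\TH_\mu}{\prod_{c\in\mu}(1-q^{a(c)+1}t^{-l(c)})(1-q^{-a(c)}t^{l(c)+1})}.
\]
\end{prop}

Consequently, tensoring $\cG$ with the Schur functor $S_\nu(B)$ applies $\Delta_{s_\nu}$ to $\mathcal F(\cG)$. Also, $\TH_\mu$ can occur in $\mathcal F(\cG)$ only if $I_\mu$ lies in the support of $\cG$.

The last result we quote is the acyclicity lemma of Peskine and Szpiro.

\begin{prop}[\cite{PS}]\label{prop:ps}
Let $0\to F_d\to\dots\to F_0$ be a complex of finite free modules over a Noetherian local ring of depth at least $d$. If its homology in positive degrees has finite length, then that homology is zero.
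\end{prop}

Our first lemma is a standard dimension count. Let $H_n^\circ\subseteq H_n$ be the open set of reduced subschemes.

\begin{lemma}\label{lem:dim}
\
\begin{enumerate}
\item[a)] For $k\ge1$, the ideals $I\in D_k$ supported at the origin form a set of dimension at most $n-k$.
\item[b)] The ideals whose support has exactly $s$ points off $L$ form a set of dimension at most $n+s$.
\item[c)] The set $D_k\setminus H_n^\circ$ has codimension greater than $k$ in $H_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
An ideal supported at the origin is a free $GL_n$-orbit of triples consisting of two commuting nilpotent matrices $x,y$ and a cyclic vector. Here $\kappa$ is the number of Jordan blocks of $y$. Fix the Jordan type of $y$, with $c$ blocks, and let $C$ be its centralizer algebra. The semisimple quotient of $C$ is a product of matrix algebras whose sizes add up to $c$. So the nilpotent elements have codimension $c$ in $C$, and the corresponding ideals have dimension at most
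\[
(n^2-\dim C)+(\dim C-c)+n-n^2=n-c .
\]
This gives a).

Now decompose an arbitrary subscheme according to its support. A piece of length $m$ off $L$ depends on at most $2+(m-1)$ parameters. A piece of length $m$ on $L$, contributing $c\ge1$ to $\kappa$, depends on at most $1+(m-c)$ parameters. Thus the subschemes with $r$ support points and a given value of $\kappa$ have dimension at most $n+r-\kappa$. Since $\kappa\ge r-s$ we get b), and the cases $r<n$ give c).
\end{proof}

The second lemma sharpens Proposition \ref{prop:free} locally. Informally, each point off $L$ is free to move vertically, and this lowers the projective dimension by one.

\begin{lemma}\label{lem:pd}
Let $z=(z_1,\dots,z_n)\in(\CC^2)^n$, and suppose that exactly $s$ distinct points among the $z_i$ lie off $L$. Then the localization of $R_k(n,l)$ at $z$ has projective dimension at most $n-s$ over $R_z$.
\end{lemma}

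\begin{proof}
Call this finite $R_z$-module $Y$, and assume $Y\neq0$. Renumber the points so that $z_1,\dots,z_s$ are distinct and off $L$. Put $\xi_i=x_i-x_i(z)$ and $\eta_i=y_i-y_i(z)$. By the Auslander--Buchsbaum formula it is enough to show that $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_s$ is a regular sequence on $Y$. For the $\xi_i$ this is Proposition \ref{prop:free}.

Fix $j\le s$, and let
\[
Y_j=Y/(\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_{j-1})Y.
\]
Choose $g\in y\,\CC[x,y]$ with $g(z_j)=1$ and $g(z_i)=0$ for $i<j$. Consider the derivation
\[
\delta=\sum_{i=1}^ng(x_i,y_i)\,\partial_{y_i}+\sum_{u=1}^lg(a_u,b_u)\,\partial_{b_u}.
\]
It preserves the ideals $(y_i)$ and $(a_u-x_i,\,b_u-y_i)$. Hence it preserves the ideal of each subspace of our arrangement. As it also preserves $R$, it acts on $Y$. It kills the $\xi_i$, and $\delta\eta_i\in(\xi_i,\eta_i)$ for $i<j$. So it acts on $Y_j$. Finally, $\delta\eta_j$ is a unit in $R_z$.

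Write $\eta=\eta_j$, and let $N\subseteq Y_j$ be the submodule of elements killed by a power of $\eta$. The Leibniz rule shows that $\delta N\subseteq N$. If $\eta^ev=0$ with $e\ge1$, it also gives
\[
\eta^{e-1}\big(e\,(\delta\eta)\,v+\eta\,\delta v\big)=0 .
\]
By induction on $e$, the expression in parentheses lies in $\eta N$, and therefore so does $v$. Thus $N=\eta N$, and $N=0$ by Nakayama's lemma. This says that $\eta_j$ is not a zero divisor on $Y_j$.
\end{proof}

\section{Proof of Theorem \ref{thm:van}}

Let $\fa_k^l$ be the kernel of $R(n,l)\to R_k(n,l)$, and set $\fa_{n+1}^l=R(n,l)$. We have a chain of ideals
\[
0=\fa_0^l\subseteq\fa_1^l\subseteq\dots\subseteq\fa_{n+1}^l=R(n,l).
\]
When $l=0$ we drop the superscript. Thus $\fa_k\subseteq R$ is generated by the products of $n-k+1$ distinct $y_i$. Let $\cI_k$ be the ideal sheaf of $D_k$, with $\cI_{n+1}=\cO_{H_n}$. Our goal is the equality $\Psi(\fa^l_k)=\cI_k\otimes B^{\otimes l}$. The first step is to show that the left side is a sheaf.

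\begin{prop}\label{prop:tor}
For all $i>0$ we have $\Tor_i^R(\cO_{X_n},R_k(n,l))=0$.
\end{prop}

\begin{proof}
Suppose not. Let $S$ be an irreducible component of the union of the supports of these sheaves on $X_n$. On a dense open subset of $S$, the number of distinct points off $L$ takes a constant value $s$. Since $\rho$ is finite, Lemma \ref{lem:dim} b) shows that $S$ has codimension at least $n-s$. Since $X_n$ is Cohen--Macaulay, its local ring $A$ at the generic point of $S$ has depth at least $n-s$.

Apply Lemma \ref{lem:pd} at the image of a closed point of that open subset. It shows that the modules $\Tor_i^R(A,R_k(n,l))$ are the homology of a free $A$-complex of length at most $n-s$. For $i>0$ they have finite length and are not all zero. This contradicts Proposition \ref{prop:ps}.
\end{proof}

By Proposition \ref{prop:proc}, $P^\vee$ is the direct image of a line bundle on $X_n$. Hence $\Psi(R_k(n,l))$ is a sheaf. The long exact sequence then shows that $\Psi(\fa_k^l)$ is a subsheaf of $\Psi(R(n,l))=B^{\otimes l}$. By the description of the counit,
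\begin{equation}\label{eq:image}
\Psi(\fa_k^l)=\text{the image of the contraction }\ P^\vee\otimes_\CC\fa_k^l\longrightarrow B^{\otimes l}.
\end{equation}
We need not take invariants in \eqref{eq:image}, because the contraction is $S_n$-invariant.

\begin{lemma}\label{lem:fitt}
We have $\Psi(\fa_k)=\cI_k$.
\end{lemma}

\begin{proof}
The bundle $P$ is generated by the sections in $R$. By \eqref{eq:image} and the pairing of Proposition \ref{prop:proc}, the sheaf $\Psi(\fa_k)\otimes\bigwedge^nB$ is therefore generated by the antisymmetrizations of the monomials in $\fa_k$. With $m=n-k+1$, these are the sections
\[
yf_1\wedge\dots\wedge yf_m\wedge f_{m+1}\wedge\dots\wedge f_n ,
\]
where the $f_i$ are monomials in $x,y$. As the monomials generate $B$, these sections generate the product of $\bigwedge^nB$ and the ideal of $m\times m$ minors of $y$.
\end{proof}

We now pass to the successive quotients. For $0\le k\le n$, set
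\[
W_k=\fa_{k+1}/\fa_k,\qquad \cW_k=\cI_{k+1}/\cI_k=\Psi(W_k).
\]
Sorting monomials by the set $T$ of indices $i$ for which $y_i$ is absent gives
\begin{equation}\label{eq:W}
W_k=\bigoplus_{|T|=k}\Big(\prod_{i\notin T}y_i\Big)\,R/(y_i:i\in T).
\end{equation}
This module is induced from $S_k\times S_{n-k}$. Therefore
\begin{equation}\label{eq:FW}
\mathcal F(\cW_k)=\Frob W_k=t^{n-k}\,h_k\big[\tfrac X{1-q}\big]\,h_{n-k}\big[\tfrac XM\big].
\end{equation}

Over $H_n^\circ$, the map $\rho$ is the $S_n$-cover by $n$-tuples of distinct points. There $\Psi$ is simply descent of equivariant sheaves along this cover. The next lemma lets us check statements on this open set alone.

\begin{lemma}\label{lem:cm}
The sheaf $\cW_k$ is Cohen--Macaulay of pure codimension $k$. All associated points of $\cW_k$ and of $\cO_{D_k}$ lie in $H_n^\circ$, and $D_k$ is reduced.
\end{lemma}

\begin{proof}
By \eqref{eq:W} we have, up to a shift of degree,
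\[
\cW_k=\big(P^\vee\otimes^L_RR/(y_1,\dots,y_k)\big)^{S_k\times S_{n-k}}.
\]
The Koszul complex of $y_1,\dots,y_k$ thus gives $\cW_k$ a locally free resolution of length $k$. Its support is contained in $D_k$. That set has codimension at least $k$, as is clear on $H_n^\circ$ and follows from Lemma \ref{lem:dim} c) elsewhere. Hence $\cW_k$ is Cohen--Macaulay of pure codimension $k$. Its associated points are points of $D_k$ of codimension $k$, so by Lemma \ref{lem:dim} c) they lie in $H_n^\circ$.

The sheaf $\cO_{D_k}$ is filtered by the $\cW_j$ with $j\ge k$, so its associated points also lie in $H_n^\circ$. On the cover of $H_n^\circ$, the ideal $\cI_k$ pulls back to the radical ideal $\fa_k$. Therefore $D_k$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
The ideal $\fa_k^l$ contains the product of any element of $\fa_k$ with any polynomial in the $a_u,b_u$. These polynomials generate $B^{\otimes l}$. So \eqref{eq:image} and Lemma \ref{lem:fitt} give
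\[
\Psi(\fa_k^l)\supseteq\cI_k\otimes B^{\otimes l}.
\]

For the reverse inclusion, let $I\in H_n^\circ$. The fibre of $P\otimes B^{\otimes l}$ at $I$ is the ring of functions on the finitely many points of the polygraph lying over $I$. If $I\in D_k$, every element of $\fa_k^l$ vanishes at these points. Since $D_k$ is reduced, the image of $\Psi(\fa_k^l)$ in $\cO_{D_k}\otimes B^{\otimes l}$ is zero on $H_n^\circ$. By Lemma \ref{lem:cm} it is zero everywhere.

We conclude that $\Psi(\fa_k^l)=\cI_k\otimes B^{\otimes l}$, and so $\Psi(R_k(n,l))=\cO_{D_k}\otimes B^{\otimes l}$. Applying $\Phi$ proves the theorem.
\end{proof}

The same equality gives $\Psi(\fa_{k+1}^l/\fa_k^l)=\cW_k\otimes B^{\otimes l}$. We thus obtain the form of the theorem that will be used below:
\begin{equation}\label{eq:van}
H^i\big(H_n,\ \cW_k\otimes P\otimes B^{\otimes l}\big)=0\qquad\text{for all $i>0$ and $l\ge0$.}
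\end{equation}

\section{The symmetric function side}

Fix $1\le k\le n$. A comparison of \eqref{eq:FW} with Proposition \ref{prop:hag} shows what remains to be done. We must realize the operator $(1-q^k)\mathbf\Pi$ by an exact complex whose terms are covered by \eqref{eq:van}. Haiman's resolution of the punctual Hilbert scheme \cite{H02} serves as the model. We first record which $k$ points lie on $L$.

Let $\mathbb A^k$ be the space of monic polynomials
\[
g(x)=x^k-\varepsilon_1x^{k-1}+\dots+(-1)^k\varepsilon_k ,
\]
with $\varepsilon_j$ of weight $q^j$. Let $\tilde D\subseteq H_n\times\mathbb A^k$ be the closed subscheme of pairs $(I,g)$ with $I\subseteq(y,g(x))$. On $\tilde D$ the polynomial $g$ divides the characteristic polynomial of $x$ acting on $B$. Hence the projection $\pi:\tilde D\to H_n$ is finite. Its image lies in $D_k$.

\begin{lemma}\label{lem:lift}
There is a bigraded Cohen--Macaulay sheaf $\tilde\cW$ on $\tilde D$, of pure dimension $2n-k$, with $\pi_*\tilde\cW=\cW_k$.
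\end{lemma}

\begin{proof}
Let $\varepsilon_j$ act on the summand $T$ of \eqref{eq:W} as multiplication by $e_j(x_i:i\in T)$. These operators commute with one another, with $R$ and with $S_n$. They therefore act on $\cW_k=\Psi(W_k)$, and make it the direct image of a coherent sheaf $\tilde\cW$ on $H_n\times\mathbb A^k$.

On the cover of $H_n^\circ$, the summand $T$ is the structure sheaf of the locus where $z_i\in L$ for all $i\in T$. These $z_i$ are disjoint sections of $L$, so $I\subseteq\big(y,\prod_{i\in T}(x-x_i)\big)$ holds scheme-theoretically on that locus. Thus the ideal of $\tilde D$ annihilates $\tilde\cW$ over $H_n^\circ$. By Lemma \ref{lem:cm} it does so everywhere. Since $\pi$ is finite, $\tilde\cW$ inherits its depth and dimension from $\cW_k$.
\end{proof}

On $\tilde D$ we have a surjection $\pi^*B\to\cO[x]/(g)$, which is split by the sections $1,x,\dots,x^{k-1}$. Its kernel $K$ is a bundle of rank $n-k$ with fibre $(y,g)/I$. As bigraded bundles,
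\begin{equation}\label{eq:split}
\pi^*B=K\oplus\big(\cO\oplus q\,\cO\oplus\dots\oplus q^{k-1}\cO\big).
\end{equation}
Let $\tau:K\to\cO$ send $f$ to the trace of multiplication by $f$ on $\pi^*B$, that is, to $\sum_if(z_i)$.

For $d\in\{k,n\}$, consider the bundle of rank $n$
\[
V_d=K\oplus q\,\cO\oplus\dots\oplus q^{k-1}\cO\oplus q^d\,\cO ,
\]
together with the degree preserving map
\[
\sigma_d=(\tau,\varepsilon_1,\dots,\varepsilon_{k-1},\gamma_d):V_d\longrightarrow\cO .
\]
Here $\gamma_k=\varepsilon_k$, while for $n>k$ we take $\gamma_n=x_1x_2\cdots x_n$, the determinant of $x$ on $B$.

\begin{prop}\label{prop:kos}
The Koszul complex of $\sigma_d$,
\begin{equation}\label{eq:kos}
0\to\tilde\cW\otimes\textstyle\bigwedge^nV_d\to\dots\to\tilde\cW\otimes V_d\to\tilde\cW ,
\end{equation}
is a resolution of a sheaf $\cE_d$ with projective support.
\end{prop}

\begin{proof}
Let $(I,g)$ be a zero of $\sigma_d$. Applying $\tau$ to $y^m$ and to $g(x)^m$, for all $m\ge1$, shows that $y_i=0$ and $g(x_i)=0$ for every $i$.

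We claim that $g=x^k$. For $d=k$ this is immediate. Otherwise $g$ equals $x^k$ plus a constant, and $\gamma_n=0$ makes some $x_i=0$ a root of $g$, so the constant is zero.

Thus $I$ is supported at the origin and lies in $D_k$. The zero locus of $\sigma_d$ is therefore projective, and by Lemma \ref{lem:dim} a) it has dimension at most $n-k$. Locally $\sigma_d$ consists of $n$ functions, and $\tilde\cW$ is Cohen--Macaulay of pure dimension $2n-k$. At each of their common zeros in the support of $\tilde\cW$, these functions must then form a regular sequence on $\tilde\cW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define
\[
N_{d,\nu}=H^0\big(\tilde D,\ \cE_d\otimes S_\nu(K)\otimes\pi^*P\big).
\]
By Proposition \ref{prop:kos}, this is a finite dimensional bigraded $S_n$-module.

Tensor \eqref{eq:kos} with $S_\nu(K)\otimes\pi^*P$. By \eqref{eq:split}, each $\bigwedge^jV_d\otimes S_\nu(K)$ is a direct sum of summands of tensor powers of $\pi^*B$, up to shifts of degree. By \eqref{eq:van} and the finiteness of $\pi$, no term of the resulting complex has higher cohomology. Its global sections therefore form a resolution of $N_{d,\nu}$. In particular, $N_{d,\nu}$ is a quotient of a summand of $\fa_{k+1}^{|\nu|}/\fa_k^{|\nu|}$, so its degrees are nonnegative. Moreover,
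\begin{equation}\label{eq:euler}
\Frob N_{d,\nu}=\sum_{j=0}^n(-1)^j\,
\mathcal F\Big(\pi_*\big(\tilde\cW\otimes{\textstyle\bigwedge^j}V_d\otimes S_\nu(K)\big)\Big).
\end{equation}

It remains to evaluate this sum. By \eqref{eq:split}, the class of $K$ in the Grothendieck ring is the pullback of $[B]-[k]_q$. The projection formula and Proposition \ref{prop:ab} now show that \eqref{eq:euler} is obtained from $\mathcal F(\cW_k)$ by multiplying the coefficient of each $\TH_\mu$ by
\begin{equation}\label{eq:eig}
s_\nu\big[B_\mu-[k]_q\big]\;(q;q)_{k-1}\,(1-q^d)\sum_{j=0}^{n-k}(-1)^je_j\big[B_\mu-[k]_q\big].
\end{equation}

Since $\cW_k$ is supported on $D_k$, only partitions with $\mu_1\ge k$ occur. For such a $\mu$, the alphabet $B_\mu-[k]_q$ consists of the weights of the $n-k$ cells that remain when the first $k$ cells of the first row are removed. The sum in \eqref{eq:eig} is the product of the factors $1-q^{a'(c)}t^{l'(c)}$ over these cells. The factor $(q;q)_{k-1}$ supplies the removed cells other than $(0,0)$. So \eqref{eq:eig} equals
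\[
(1-q^d)\,\Pi_\mu\,s_\nu\big[B_\mu-[k]_q\big].
\]
Using \eqref{eq:FW} and then Proposition \ref{prop:hag}, we obtain
\[
\Frob N_{d,\nu}
=(1-q^d)\,\Delta^{(k)}_{s_\nu}\,\mathbf\Pi\Big(t^{n-k}h_k\big[\tfrac X{1-q}\big]h_{n-k}\big[\tfrac XM\big]\Big)
=\frac{[d]_q}{[k]_q}\,\Delta^{(k)}_{s_\nu}\nabla E_{n,k}.
\]
The choices $d=k$ and $d=n$ give parts $a)$ and $b)$ of \eqref{eq:main}.
\end{proof}

\end{document}
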